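# Berthelot's holonomicity conjectures, with and without Frobenius structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Berthelot's four conjectures on the stability of holonomic $F$-$\mathcal D^\dagger$-modules on arbitrary smooth formal schemes. They were known for curves and for projective formal schemes. We also determine what remains true without a Frobenius structure. Proper direct images preserve holonomicity with no non-Liouville hypothesis, and each of the other three conjectures holds whenever the object in question is coherent.

## 1. Introduction

Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, perfect residue field $k$ and fraction field $K$. Formal schemes are smooth, separated, quasi-compact and equidimensional over $V$. We write $X_0$ for the special fibre of $X$ and $d_X$ for its dimension. For a divisor $T\subset X_0$, possibly empty, we abbreviate Berthelot's sheaves as
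$$\mathcal D^m_X=\widehat{\mathcal D}^{(m)}_X,\qquad \mathcal D^\dagger_X=\mathcal D^\dagger_{X,\mathbb Q},\qquad \mathcal D^\dagger_X(T)=\mathcal D^\dagger_X({}^\dagger T)_{\mathbb Q}.$$

A coherent $\mathcal D^\dagger_X$-module $E$ is *holonomic* if $\mathcal Ext^i(E,\mathcal D^\dagger_X)=0$ for $i\ne d_X$ [C11a]. For modules with a Frobenius structure, called $F$-modules, this agrees with Berthelot's definition [V00]. When we speak of such structures, we fix a lift to $V$ of a power of the Frobenius of $k$. A bounded complex is holonomic if its cohomology sheaves are. We put
$$\dim E=2d_X-\inf\{i:\mathcal Ext^i(E,\mathcal D^\dagger_X)\neq0\}.$$

Berthelot proposed holonomic $F$-complexes as the coefficients of $p$-adic cohomology, and made four conjectures [B02, 5.3.6].

- **(A)** Direct images preserve holonomicity of $F$-complexes whose support is proper over the target.
- **(B)** Extraordinary inverse images preserve holonomic $F$-complexes.
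- **(C)** Local cohomology preserves holonomic $F$-complexes.
- **(D)** A coherent $F$-$\mathcal D^\dagger_X(T)$-module that is holonomic outside $T$ is a holonomic $\mathcal D^\dagger_X$-module.

Conjecture (D) is known to imply the others; see [B02, 5.3.6] and [C09, §8].

### Previous results

With Frobenius structure, the conjectures were proved for curves by Caro [C06], Noot-Huyghe and Trihan [NT], and Caro and Tsuzuki [CT]. To bypass them in higher dimension, Caro introduced the a priori smaller class of overholonomic complexes [C09]. Caro and Tsuzuki [CT] proved that it contains the overconvergent $F$-isocrystals, using Kedlaya's semistable reduction theorem [K11]. Caro then proved the conjectures for projective formal schemes [C11b]. That result does not give the local statements, because a holonomic module on an open formal subscheme need not extend to a compactification.

Without Frobenius structure, (D) is false. Berthelot's example at the end of [B96], built from a Liouville exponent, is not even $\mathcal D^\dagger$-coherent. Caro proved (D) on projective curves under non-Liouville hypotheses [C10]. He also proved that a module is holonomic if all its localizations remain coherent after every base change [C16a].

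### New results

The first two theorems involve no Frobenius structure and no condition on exponents.

**Theorem 1.** *Let $f:X\to Y$ be a morphism, and let $E$ be a coherent $\mathcal D^\dagger_X$-module whose support is proper over $Y$. Then, for all $j$,*
$$\dim \mathcal H^j(f_+E)-d_Y\le \dim E-d_X .$$
*In particular, (A) holds for all holonomic complexes.*

**Theorem 2.**

1. *Let $E$ be a holonomic complex on $X$ and $Z\subset X_0$ a closed subset. If $R\Gamma^\dagger_ZE$ has $\mathcal D^\dagger_X$-coherent cohomology, it is holonomic.*
2. *Let $E$ be a holonomic complex on $X$ and $f:X'\to X$ a morphism. If $f^!E$ is coherent, in the usual sense recalled in (S5) below, it is holonomic.*
3. *Let $E$ be a coherent $\mathcal D^\dagger_X(T)$-module that is holonomic outside $T$. Then $E$ is a holonomic $\mathcal D^\dagger_X$-module if and only if it is a coherent $\mathcal D^\dagger_X$-module.*

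**Theorem 3.** *Conjectures (A), (B), (C) and (D) hold on all smooth formal schemes. An $F$-complex is holonomic if and only if it is overholonomic. Holonomic $F$-complexes are also stable under tensor product.*

### Method

The direct image of a coherent module is glued from de Rham complexes of affine open sets. These complexes are not coherent, and their cohomology need not be separated. We nevertheless bound their dimension, by localizing them at points of the centre of $\mathcal D^m_Y$ modulo $\pi$. At points of too large a dimension, the localized complexes become acyclic after inverting $p$ (Proposition 3.2). This gives Theorem 1. Theorem 2 also needs a Baire category argument and operators having different levels in different variables. Neither proof uses a monodromy theorem.

Theorem 3 uses [CT] and follows Caro's induction on the support [C11b]. We replace the projective input by a local Noether normalization adapted to $T$.

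Supports over the centre are the $p$-supports studied by Kontsevich and Bitoun; see [Bit]. Lemma 3.1 adapts the familiar computation behind Kashiwara's equivalence.

## 2. Standard facts

None of the following facts needs a Frobenius structure.

**(S1) Coherent modules** [B96, §§3.3–3.6, 4.3]. Coherent modules over $\mathcal D^m$, $\mathcal D^m_K$ and $\mathcal D^\dagger$ satisfy Theorems A and B on affines. The maps $\mathcal D^m_K\to\mathcal D^{m+1}_K$ are flat, and so are the maps $\mathcal D^\dagger(T)\to\mathcal D^\dagger(T')$ for $T\subset T'$. Every coherent $\mathcal D^\dagger$-module has a *model*: it is $\mathcal D^\dagger\otimes E^\circ$ for a $\pi$-torsion-free coherent $\mathcal D^m$-module $E^\circ$, for some $m$. A coherent $\mathcal D^\dagger(T)$-module that vanishes outside $T$ is zero.

**(S2) Direct images** [B02, §§3.5, 4.3]. Direct images are transitive, at each level and in the limit. If the support of a coherent $\mathcal D^m_X$-module $E^\circ$ is proper over $Y$, then $f_+E^\circ$ is coherent and
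$$f_+(\mathcal D_X^\dagger\otimes E^\circ)\simeq\mathcal D^\dagger_Y\otimes f_+E^\circ.$$
This is often stated for proper $f$. Properness enters only through coherence modulo $\pi$, proved by resolving by modules induced from coherent $\mathcal O$-modules. These can be chosen with support in that of $E^\circ$.

**(S3) Duality** [V00, NH, C11a]. Bounded coherent $\mathcal D^\dagger(T)$-complexes are perfect. Their duality functor $\mathbb D_T$ satisfies biduality and commutes with enlarging $T$. A nonzero coherent $\mathcal D^\dagger_X$-module satisfies Bernstein's inequality $\dim E\ge d_X$.

**(S4) The Berthelot–Kashiwara theorem** [B02, 5.3.3], [C04, §3.1]. Let $i:X\to P$ be a closed immersion, and let $T$ be a divisor of $P_0$ that induces a divisor of $X_0$. Then $i_+$ is an exact equivalence from coherent $\mathcal D_X^\dagger(T\cap X_0)$-modules to coherent $\mathcal D_P^\dagger(T)$-modules supported on $X_0$. Its inverse takes the sections killed by the ideal of $X$, with the usual twist.

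**(S5) Local cohomology** [B02, §4], [C04, §2.2], [C09, §1], [C16b]. Operations are taken in Berthelot's category $\underrightarrow{LD}^b_{\mathbb Q,\mathrm{qc}}(\mathcal D^\bullet_X)$ of inductive systems. The categories $D^b_{\rm coh}(\mathcal D^\dagger_X(T))$ embed in it fully faithfully, compatibly as $T$ varies. An object is *coherent* if it comes from $D^b_{\rm coh}(\mathcal D^\dagger_X)$. By its cohomology we mean that of its inductive limit.

We use Caro's functors $R\Gamma_Z^\dagger$. For a divisor $T$ there is a triangle
$$R\Gamma^\dagger_TE\to E\to E({}^\dagger T)\to,$$
where $({}^\dagger T)$ is extension of scalars on coherent complexes. These functors commute with one another, and $f_+R\Gamma^\dagger_{f^{-1}Z}\simeq R\Gamma^\dagger_Zf_+$. For a closed immersion $i:X\to P$ we have $i_+i^!\simeq R\Gamma^\dagger_{X_0}$. If $E$ is a coherent $\mathcal D^\dagger(T)$-module supported in $Z$, then $R\Gamma^\dagger_ZE\simeq E$.

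## 3. A vanishing theorem

Throughout, "torsion" and "complete" refer to $\pi$, and a bar denotes reduction modulo $\pi$.

### Supports

A *pair* $(R,A)$ consists of a complete torsion-free $V$-algebra $R$ and a central $k$-subalgebra $A\subset\bar R$, essentially of finite type, over which $\bar R$ is finite. Then $R$ is left and right noetherian.

For $z\in\operatorname{Spec}A$ put $\delta(z)=\operatorname{trdeg}_k\kappa(z)$. This number drops under proper specialization.

Let $M$ be a finite $R_K$-module. A *lattice* in $M$ is a finite $R$-submodule $L$ with $L_K=M$. Put
$$\ell_z(M)=\operatorname{length}_{A_z}\bar L_z\in\mathbb N\cup\{\infty\}.$$
This does not depend on $L$. It suffices to compare lattices with $\pi L\subset L'\subset L$, and then both reductions are extensions built from $L/L'$ and $L'/\pi L$. Using induced lattices, one sees that $\ell_z$ is additive in short exact sequences.

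Define the closed set $\operatorname{Supp}M=\{z:\ell_z(M)\ne0\}$, and let $\dim M$ be the supremum of $\delta$ on it. By Nakayama's lemma, the support is empty only if $M=0$.

**Lemma 3.1.** *Let $a,b$ be $R_K$-linear endomorphisms of a finite $R_K$-module $M$, with $[a,b]=\pm1$. Then $a$ is injective and $\dim(M/aM)\le\dim M-1$.*

*Proof.* Put $N=\ker a$. On $N$ we have $a^jb^j=\pm j!$, and $a^jb^i=0$ for $i<j$. Since $K$ has characteristic zero, $\sum_jb^jN$ is a direct sum of copies of $N$. As $M$ is noetherian, $N=0$.

At a generic point $z$ of $\operatorname{Supp}M$, the length $\ell_z(M)$ is finite. Additivity gives $\ell_z(M/aM)=0$. Thus $\operatorname{Supp}(M/aM)$ is a subset of $\operatorname{Supp}M$ containing none of its generic points. ∎

### Weyl algebras over a pair

Fix $m\geq 0$ and put $q=p^{m+1}$. Let $W_r=W_r^{(m)}$ be the algebra of differential operators of level $m$ on $\mathbb A^r_V$. It has the $V$-basis $x^\alpha\partial^{\langle\beta\rangle}$, where
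$$\partial_i^{\langle n\rangle}=\lfloor n/p^m\rfloor!\;\partial_i^n/n!.$$
The classes $u_i$ of $x_i^q$ and $v_i$ of $\partial_i^{\langle q\rangle}$ are central in $\bar W_r$, and $\bar W_r$ is finite free over $k[u,v]$.

For $g\in GL_r(V)$, the coordinate change $x'=gx$, $\partial'={}^tg^{-1}\partial$ preserves $W_r$. It induces
$$u'=hu,\qquad v'={}^th^{-1}v,\qquad\text{where }h=(\bar g_{ij}^{\,q}).\tag{1}$$
To check this for $v$, expand $p!\,(\sum c_j\partial_j)^q/q!$. The coefficient of $\partial^{\langle\beta\rangle}$ is $c^\beta p!/\prod_j\lfloor\beta_j/p^m\rfloor!$. It is divisible by $p$ unless $\beta$ has only one nonzero entry.

For a pair $(R,A)$, let $R\langle W_r\rangle$ be the completion of $R\otimes_VW_r$. Then $(R\langle W_r\rangle,A[u,v])$ is a pair. For an $R\langle W_r\rangle$-module $M$, let $\operatorname{Kos}(x;M)$ and $\operatorname{Kos}(\partial;M)$ be the Koszul complexes of $x_1,\dots,x_r$ and of $\partial_1,\dots,\partial_r$. They are complexes of $R$-modules in degrees $0,\dots,r$.

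**Proposition 3.2.** *Let $e$ be an integer. Suppose that $A$ is semilocal and that $\delta(y)>e$ at each closed point $y$. If $M$ is a finite $R\langle W_r\rangle_K$-module with $\dim M\le e+r$, then $\operatorname{Kos}(x;M)$ and $\operatorname{Kos}(\partial;M)$ are acyclic.*

*Proof.* We use induction on $r$. If $r=0$, every point of $\operatorname{Spec}A$ has $\delta>e$, so $M=0$.

Let $r\ge1$, and put $\Lambda=\operatorname{Supp}M\subset\mathbb A^{2r}_A$. Let $\Lambda_\infty\subset\mathbb P^{2r-1}_A$ be the part at infinity of its closure in $\mathbb P^{2r}_A$. Points of $\Lambda_\infty$ are proper specializations of points of $\Lambda$, so they have $\delta\le e+r-1$. Hence each closed fibre $\Lambda_{\infty,y}$ has dimension at most $r-2$.

For $h\in GL_r$, use the coordinates $u',v'$ of (1). The equations $u'_i=v'_i=0$ for $i<r$ define a line $L_h\subset\mathbb P^{2r-1}$. It joins $(a,0)$ and $(0,b)$, where $a$ and $b$ are the last columns of $h^{-1}$ and ${}^th$.

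Consider the closures of the images of $\Lambda_{\infty,y}$ under the two rational projections $\mathbb P^{2r-1}\dashrightarrow\mathbb P^{r-1}$. Both have dimension at most $r-2$. If $[a]$ avoids the first and $[b]$ avoids the second, then $L_h$ misses $\Lambda_{\infty,y}$. This is a dense open condition on $h$.

There are finitely many $y$, and each $\kappa(y)\otimes_kk^{\rm alg}$ is a finite product of fields. So some $h\in GL_r(k^{\rm alg})$ satisfies all these conditions. A finite unramified extension of $V$ changes neither the hypotheses nor the conclusion, so we may assume $h\in GL_r(k)$. Since $k$ is perfect, $h$ comes from some $g\in GL_r(V)$ as in (1). Make this coordinate change. It replaces both Koszul complexes by isomorphic ones.

The intersection of $\Lambda_\infty$ with $L_h\times\operatorname{Spec}A$ is proper over $A$ and has empty closed fibres. It is therefore empty. It follows that the projection
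$$\Lambda\to\mathbb A^{2r-2}_A$$
forgetting $u_r$ and $v_r$ is finite.

Put $R'=R\langle W_{r-1}\rangle$. By this finiteness, the reduction of a lattice in $M$ is finite over $\bar R'$. By completeness, the lattice is finite over $R'$. The support of $M$ over $R'$ is the image of $\Lambda$, so its dimension is still at most $e+r$.

The operators $x_r$ and $\partial_r$ are $R'$-linear. By Lemma 3.1, $\partial_r$ is injective on $M$, and $M/\partial_rM$ is a finite $R'_K$-module of dimension at most $e+r-1$. Up to a shift, $\operatorname{Kos}(\partial;M)$ is quasi-isomorphic to
$$\operatorname{Kos}(\partial_1,\dots,\partial_{r-1};M/\partial_rM),$$
which is acyclic by induction. The same argument applies to $x_r$. ∎

### A dimension bound for complexes that are not coherent

Let $(R,A)$ be a pair and $z\in\operatorname{Spec}A$. Let $\Sigma_n$ be the multiplicative set of central elements of $R/\pi^n$ whose reduction lies in $A\smallsetminus z$.

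If $a\in R$ is central modulo $\pi^j$, with $j\geq1$, then for all $b\in R$,
$$[a^p,b]\equiv p\,a^{p-1}[a,b]\equiv0\pmod{\pi^{j+1}}.$$
So every element of $A\smallsetminus z$ has a power that lifts to $\Sigma_n$. Consequently the rings $\Sigma_n^{-1}(R/\pi^n)$ are compatible under reduction.

For any torsion-free $R$-module $L$, put
$$L_z=\varprojlim_n\Sigma_n^{-1}(L/\pi^nL).$$
The $n$-th term is flat over $V/\pi^n$. Thus $L_z$ is complete and torsion-free, and its reduction is the ordinary localization of $\bar L$ at $z$. In particular, $(R_z,A_z)$ is a pair.

A complex of complete torsion-free modules is acyclic if its reduction is acyclic. Hence $(-)_z$ sends any morphism of torsion-free complexes that is a quasi-isomorphism modulo $\pi$ to a quasi-isomorphism. It therefore defines a $V$-linear triangulated functor on $D^-(R)$. This functor preserves upper cohomological bounds, and can be computed on any bounded above torsion-free complex.

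**Definition.** A complex $C\in D^-(R)$ is *$e$-small* if $C_z[1/\pi]=0$ whenever $\delta(z)>e$. It is *negligible* if each $H^i(C)$ is killed by a power of $\pi$.

The $e$-small complexes form a triangulated subcategory. A morphism that is an isomorphism after derived reduction modulo $\pi$ has $e$-small source if and only if it has $e$-small target.

**Proposition 3.3.**

1. *Negligible complexes are $e$-small for every $e$.*
2. *A bounded complex $C$ with finite cohomology modules is $e$-small if and only if $\dim H^i(C)_K\le e$ for all $i$.*
3. *If $L$ is a finite torsion-free $R\langle W_r\rangle$-module with $\dim L_K\le e+r$, then $\operatorname{Kos}(x;L)$ and $\operatorname{Kos}(\partial;L)$ are $e$-small over $R$.*

*Proof.* (1) The identity of each truncation $\tau_{\ge-n}C$ is killed by a power of $\pi$. Hence $C_z[1/\pi]$ lies in degrees less than $-n$, for every $n$.

(2) Let $N$ be a finite module and $L$ its torsion-free quotient. By (1), $N_z[1/\pi]=L_z[1/\pi]$. This lies in degree zero, and vanishes exactly when $z\notin\operatorname{Supp}N_K$. Now use the truncation triangles of $C$.

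(3) Suppose $\delta(z)>e$. The complete module $L_z$ has finite reduction over $R_z\langle W_r\rangle$, so it is finite over that ring. Its support is the localization of the support of $L_K$. Apply Proposition 3.2 to $(R_z,A_z)$ and $L_z[1/\pi]$. ∎

## 4. Dimension and change of level

Let $Y$ be affine with étale coordinates, and put $R_l=\Gamma(Y,\mathcal D^l_Y)$. The ring $\bar R_l$ is an Azumaya algebra over its centre [GLQ]. The centre is generated by the $p^{l+1}$-th powers of functions and the level $l$ operators $\partial_i^{\langle p^{l+1}\rangle}$. It is smooth of dimension $2d_Y$.

It follows that the reduction of $R_l\langle W^{(m)}_r\rangle$ is Azumaya over a smooth algebra of dimension $2(d_Y+r)$, for any $l$ and $m$. We regard all these rings as pairs by means of these centres. Note that
$$R_m\langle W_r^{(m)}\rangle=\Gamma(\widehat{\mathbb A}^r\times Y,\mathcal D^m).$$
The next two lemmas are known when the levels agree. We need them when the levels differ.

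**Lemma 4.1.** *Let $(B,A)$ be a pair with $A$ smooth of pure dimension $n$ and $\bar B$ Azumaya over $A$. Let $M\ne0$ be a finite $B_K$-module. Then the least $i$ with $\operatorname{Ext}^i_{B_K}(M,B_K)\ne0$ is $n-\dim M$. Moreover, $\dim\operatorname{Ext}^i_{B_K}(M,B_K)\le n-i$ for all $i$.*

*Proof.* Choose a lattice $L$ and put $N^i=\operatorname{Ext}^i_B(L,B)$. The reduced trace identifies $\bar B$ with $\operatorname{Hom}_A(\bar B,A)$. We obtain exact sequences
$$0\to N^i/\pi N^i\to\operatorname{Ext}^i_A(\bar L,A)\to N^{i+1}[\pi]\to0,$$
where $[\pi]$ denotes the kernel of $\pi$. The middle term is supported in codimension at least $i$. This proves the second assertion.

Put $c=n-\dim M$. The middle term vanishes for $i<c$. Thus $N^i=0$ for $i<c$, and $N^c$ is torsion-free.

Let $z$ be a point of the support of codimension $c$. At $z$, the middle term is nonzero exactly for $i=c$. In particular $N^{c+1}/\pi$ vanishes at $z$. So does $N^{c+1}[\pi]$, because it injects into $N^{c+1}/\pi^j$ for large $j$, and hence has a finite filtration by subquotients of $N^{c+1}/\pi$. Therefore $N^c\neq0$, and so $N^c_K\ne0$. ∎

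**Lemma 4.2.** *Fix $W=W_r^{(m)}$. For $j\le l$, the map $R_j\langle W\rangle_K\to R_l\langle W\rangle_K$ is left and right flat. Extension of scalars along it does not increase dimension.*

*Proof.* We follow Berthelot's proof of [B96, 3.5.3]. We may assume $l=j+1$. Put $B=R_j\langle W\rangle$, $B'=R_l\langle W\rangle$ and $B''=B_K\cap B'$. The subring $B''$ is dense in $B'$, and $B'/B''$ is torsion-free. So $B'$ is the completion of $B''$.

Expand an element of $B''$ in the level $j$ operators of $Y$, with coefficients in $(\mathcal O(Y)\widehat\otimes W)_K$. All but finitely many terms lie in $B$. Hence $B''$ is generated over $B$ by the operators $\theta_i=\partial_i^{p^l}/(p^l)!$ in the coordinates of $Y$. They commute, and the Leibniz rule gives $[\theta_i,B]\subset B$. Filtering by degree in the $\theta_i$ shows that $B''$ is left and right noetherian.

Its completion $B'$ is therefore flat over it on both sides. Since $B''_K=B_K$, the first assertion follows. The second follows from Lemma 4.1 and flat base change for $\operatorname{Ext}$. ∎

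Let $E$ be a coherent $\mathcal D^\dagger_X$-module with model $E^\circ$, and put $E_m=\mathcal D^m_K\otimes E^\circ$. Lemma 4.1 shows that $\dim E_m$, computed on affine charts, is independent of coordinates. A coherent Ext sheaf that vanishes in the limit vanishes at some finite level. Hence
$$\dim E\le\dim E_m,\quad\text{with equality for }m\gg0.\tag{2}$$
We record three consequences.

**(D1)** In a short exact sequence of coherent modules, the dimension of the middle term is the maximum of the other two dimensions.

**(D2)** Direct image by a closed immersion of codimension $c$ raises dimension by $c$, at each level and in the limit. Indeed, in adapted coordinates it multiplies the support of the reduction by $\mathbb A^c$. Similarly, pullback by a projection $X'\times X\to X$ multiplies that support by the zero section of $X'$, and raises dimension by $d_{X'}$.

**(D3)** We have $\dim\mathcal Ext^i(E,\mathcal D_X^\dagger)\le2d_X-i$. By Bernstein's inequality, these sheaves vanish for $i>d_X$. Thus $E$ is holonomic if and only if $\dim E\le d_X$. Also, $\mathcal Ext^{d_X}(E,\mathcal D_X^\dagger)$ is always holonomic.

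## 5. Proof of Theorem 1

We may assume that $E\neq0$ and that $Y$ is affine with étale coordinates. Put $e=d_Y+\dim E-d_X$. Choose a model $E^\circ$ of level $m$ so large that $\dim E_K^\circ=\dim E$ and that $E^\circ$ vanishes outside the support of $E$.

For an open set $U\subset X$, put
$$C(U)=R\Gamma\bigl(U,\mathcal D^m_{Y\leftarrow X}\otimes^L_{\mathcal D^m_X}E^\circ\bigr)=R\Gamma\bigl(Y,(f|_U)_+(E^\circ|_U)\bigr)\in D^b(R_m).$$
We claim that $C(U)$ is $e$-small. Since $X$ is separated, Mayer–Vietoris triangles reduce the claim to affine $U$.

For affine $U$, choose a closed immersion $i:U\to P=\widehat{\mathbb A}^r\times Y$ over $Y$. Then $L=\Gamma(P,i_+(E^\circ|_U))$ is a finite torsion-free $R_m\langle W_r^{(m)}\rangle$-module. By (D2), $\dim L_K\le e+r$.

The relative de Rham complex gives a morphism of complexes of bimodules
$$\operatorname{Kos}(\partial;\mathcal D^m_P)[r]\longrightarrow\mathcal D^m_{Y\leftarrow P},\tag{3}$$
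where the derivations $\partial_i$ of $\widehat{\mathbb A}^r$ act by left multiplication. Write operators as $\sum_\beta\partial^{\langle\beta\rangle}Q_\beta$, with $Q_\beta$ involving no differentiation along $\widehat{\mathbb A}^r$. Then (3) takes the coefficient $Q_0$. Moreover,
$$\partial_i\partial_i^{\langle n\rangle}=c_n\partial_i^{\langle n+1\rangle},\qquad v_p(c_n)=\min\{v_p(n+1),m\}.$$
It follows that the cohomology of the cone of (3) is killed by a fixed power of $p$.

By transitivity of direct images and Theorem B, we get a morphism
$$\operatorname{Kos}(\partial;L)[r]\to C(U)$$
with negligible cone. Parts (1) and (3) of Proposition 3.3 prove the claim.

By (S2), $C(X)$ has finite cohomology modules. They have dimension at most $e$ after inverting $p$, by Proposition 3.3(2). Now (S2) and inequality (2) give $\dim\mathcal H^j(f_+E)\le e$. The assertion on holonomic complexes follows from (D1), (D3) and truncation. ∎

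## 6. Proof of Theorem 2

Let $Y$ be affine with étale coordinates, and put $d=d_Y$. Write
$$B_m=R_m\langle W_r^{(m)}\rangle,\qquad R^\dagger=\varinjlim R_{m,K},\qquad B^\dagger=\varinjlim B_{m,K}.$$
We identify finitely presented modules over $R^\dagger$ and $B^\dagger$ with coherent sheaves on $Y$ and $\widehat{\mathbb A}^r\times Y$. Such modules have finite resolutions by finite projective modules, since the rings at finite level have finite global dimension.

**Proposition 6.1.** *Let $M$ be a bounded complex of $B^\dagger$-modules with holonomic cohomology. If the cohomology modules of $\operatorname{Kos}(x;M)$ are finitely presented over $R^\dagger$, they are holonomic.*

*Proof.* **Step 1: descent to finite level.** We may assume that $M$ is a bounded complex of finite projective modules. Choose a quasi-isomorphism $\alpha:L\to\operatorname{Kos}(x;M)$, where $L$ is a bounded complex of finite projective $R^\dagger$-modules.

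The complexes and the map $\alpha$ descend to some level $m$. By (2), we may take $m$ so large that the cohomology of $M_m$ has dimension at most $d+r$. Choose subcomplexes of lattices $M_m^\circ$ and $L_m^\circ$ with $\alpha(L_m^\circ)\subset\operatorname{Kos}(x;M_m^\circ)$.

For $n\ge m$, let $M_n^\circ$ and $L_n^\circ$ be the lattices they generate after extending scalars to $B_{n,K}$ and $R_{n,K}$. Put
$$C_n=\operatorname{Kos}(x;M_n^\circ),\qquad G_n=\operatorname{Cone}(L^\circ_n\to C_n).$$
The $G_{n,K}$ are complexes of Banach spaces with unit balls $G_n$. They lie in a fixed range of degrees, and their inductive limit is acyclic. We denote all transition maps by $\tau$.

**Step 2: uniform vanishing.** Fix $n$ and a degree $i$. Let $\mathcal Z$ be the Banach space of cycles in $G^i_{n,K}$. For $n'\ge n$, consider the Banach space
$$Q_{n'}=\{(a,b)\in\mathcal Z\times G^{i-1}_{n',K}:\tau a=db\}.$$
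The images of the $Q_{n'}$ cover $\mathcal Z$. By Baire's theorem and the open mapping theorem, some $Q_{n'}\to\mathcal Z$ is surjective and open. So for suitable $n'$ and $c$, the map $\pi^c\tau:G_n\to G_{n'}$ is zero on cohomology in all degrees.

For complexes lying in $s$ consecutive degrees, a composite of $s$ maps that are zero on cohomology is zero in the derived category. Hence there are $l\ge m$ and $c\geq0$ such that $\pi^c\tau:G_m\to G_l$ is zero in $D(R_m)$.

The composite $G_m[-1]\to L_m^\circ\to L_l^\circ$ factors through $\tau[-1]:G_m[-1]\to G_l[-1]$, so it is killed by $\pi^c$. Therefore $\pi^c\tau:L_m^\circ\to L_l^\circ$ factors through $C_m$ in $D(R_m)$. By adjunction we obtain morphisms
$$R_l\otimes^L_{R_m}L_m^\circ\longrightarrow R_l\otimes^L_{R_m}C_m\longrightarrow L_l^\circ\tag{4}$$
whose composite is $\pi^c$ times the natural map. The cone of this composite has finite torsion cohomology modules, so it is negligible.

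**Step 3: the middle term of (4) is $d$-small.** By truncating $M_m^\circ$, it suffices to treat $R_l\otimes^L_{R_m}\operatorname{Kos}(x;N)$, where $N$ is a finite $B_m$-module with $\dim N_K\le d+r$.

Let $F^\bullet\to N$ be a resolution by finite free modules, and put $B'=R_l\langle W_r^{(m)}\rangle$. The map
$$R_l\otimes^L_{R_m}\operatorname{Kos}(x;F^\bullet)\longrightarrow\operatorname{Kos}(x;B'\otimes_{B_m}F^\bullet)$$
is an isomorphism modulo $\pi$, because $\bar B_m=\bar R_m\otimes_k\bar W_r^{(m)}$ and $\bar B'=\bar R_l\otimes_k\bar W_r^{(m)}$.

Let $N'$ be the torsion-free quotient of $B'\otimes_{B_m}N$. By Lemma 4.2, the map $B'\otimes F^\bullet\to N'$ has negligible cone, and $\dim N'_K\le d+r$. Proposition 3.3 now gives the assertion.

**Step 4: conclusion.** Let $\delta(z)>d$ and apply $(-)_z[1/\pi]$ to (4). The composite becomes an isomorphism that factors through zero. Thus $L_l^\circ$ is $d$-small, and $\dim H^i(L^\circ_l)_K\le d$ for all $i$. By flatness and (2), the modules
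$$H^i(L)=R^\dagger\otimes_{R_{l,K}} H^i(L_l^\circ)_K$$
are holonomic. ∎

*Proof of Theorem 2.* (1) We may assume that $X$ is affine with étale coordinates, and that $Z$ is defined by the reductions of $f_1,\dots,f_r\in\mathcal O(X)$. Put $P=\widehat{\mathbb A}^r\times X$. Let $\gamma:X\to P$ be the graph of $(f_1,\dots,f_r)$, let $i$ be the zero section, and let $\rho:P\to X$ be the projection. Since $\rho\gamma=\rho i=\mathrm{id}$, (S5) gives
$$R\Gamma^\dagger_ZE\simeq\rho_+R\Gamma^\dagger_{0\times X_0}\gamma_+E\simeq i^!\gamma_+E.$$
The derived global sections of the last complex are $\operatorname{Kos}(x;M)$, where $M=R\Gamma(P,\gamma_+E)$. By (D2), $M$ has holonomic cohomology. Theorems A and B and Proposition 6.1 give the result.

(2) Factor $f$ as its graph $j:X'\to X'\times X$ followed by the projection $\rho$. The complex $E'=\rho^!E$ is holonomic by (D2). If $f^!E=j^!E'$ is coherent, so is $j_+j^!E'\simeq R\Gamma^\dagger_{j(X_0')}E'$. This complex is holonomic by (1). Hence $j^!E'$ is holonomic, by (S4) and (D2).

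(3) Suppose that $E$ is coherent over $\mathcal D_X^\dagger$, and put $d=d_X$. By (D3), the modules
$$N=\mathcal Ext^d(E,\mathcal D_X^\dagger),\qquad H=\mathcal Ext^d(N,\mathcal D_X^\dagger)$$
are holonomic, and there is a truncation map $R\mathcal Hom(E,\mathcal D_X^\dagger)\to N[-d]$. Dualizing it gives a map $H\to E$ that is an isomorphism outside $T$.

By (S1), $H({}^\dagger T)\to E$ is an isomorphism. We obtain a triangle
$$R\Gamma^\dagger_TH\to H\to E\to.$$
Its first term has coherent cohomology, so it is holonomic by (1). Hence $E$ is holonomic. The converse is part of the definition. ∎

## 7. Proof of Theorem 3

We use four further known results. We also use that the operations below commute with Frobenius pullback; see [C09, §1].

**(F1)** A holonomic $F$-module is $\mathcal O_{X,\mathbb Q}$-coherent on a dense open set [B02, 5.3.5].

**(F2)** A coherent $\mathcal D_X^\dagger(T)$-module that is $\mathcal O_{X,\mathbb Q}$-coherent outside $T$ is an isocrystal overconvergent along $T$. This is due to Berthelot; see [C06, 2.2.12].

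**(F3)** Such an isocrystal is overholonomic if it has a Frobenius structure [CT, §2.3]. Overholonomic complexes are those that remain coherent under all successions of smooth pullbacks, localizations $({}^\dagger T)$ and duality. They are stable under $f^!$, $R\Gamma^\dagger_Z$, $({}^\dagger T)$ and duality, and they are holonomic [C09, §3], [C11a].

**(F4)** Let $\rho:P\to S$ be proper and smooth, let $D$ be a divisor of $S_0$, and put $\Delta=\rho^{-1}D$. Then $\rho_+$ and $\rho^!$ give functors between $D^b_{\rm coh}(\mathcal D_P^\dagger(\Delta))$ and $D^b_{\rm coh}(\mathcal D_S^\dagger(D))$, and $\rho_+$ is left adjoint to $\rho^!$ [V04], [C06, §1.2].

**Lemma 7.1.** *Let $Z$ be a reduced affine $k$-scheme of finite type and dimension $n\ge1$. Let $g\in\mathcal O(Z)$ vanish identically on no component. There is a finite map $(y_1,\dots,y_n):Z\to\mathbb A^n_k$, étale over a dense open subset of $\mathbb A^n_k$, with $y_1\in g\,\mathcal O(Z)$.*

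*Proof.* Start with any Noether normalization. The image of the zero set of $g$ lies in a hypersurface. So some nonconstant polynomial pulls back into $g\,\mathcal O(Z)$. After a polynomial change of variables and scaling, it is monic in one variable, so it is the first coordinate of a finite self-map of $\mathbb A^n$. Composing gives a finite map $(s_1,\dots,s_n)$ with $s_1\in g\,\mathcal O(Z)$.

We now perturb $p$-th powers, as in [K05]. Since $k$ is perfect, there are functions $w_1,\dots,w_n$ whose differentials form a basis at the generic point of each $n$-dimensional component. To obtain them, choose such functions for each component, multiply by the $p$-th power of a function that vanishes on all other components but not on this one, and add. Replacing $w_1$ by $g^pw_1$, we may assume $w_1\in g\,\mathcal O(Z)$.

Each $w_i$ satisfies a monic equation over $k[s]$. Let $c$ bound the degrees of the coefficients of these equations. Choose $N\geq1$ with $p^N>c$, and put
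$$y_i=s_i^{p^N}+w_i.$$
Then $y_1\in g\,\mathcal O(Z)$ and $dy_i=dw_i$. It remains to prove finiteness.

Let $\nu$ be a valuation of the function field of a component, nonnegative on $k[y]$. Suppose that $\mu=\min_i\nu(s_i)$ is negative. Then $\nu(w_i)\ge c\mu>p^N\mu$ for all $i$. An index attaining the minimum has $\nu(y_i)<0$, a contradiction. So the $s_i$ are integral over $k[y]$ on each component, and hence on $Z$. ∎

For the next lemma, take $\rho,D,\Delta$ as in (F4). Let $Z\subset P_0$ be closed, with $Z\smallsetminus\Delta$ finite étale over $S_0\smallsetminus D$. Let $u:\mathfrak Z\to P\smallsetminus\Delta$ be a smooth closed lift of $Z\smallsetminus\Delta$. Call a coherent $F$-$\mathcal D^\dagger_P(\Delta)$-module *lisse* if its restriction outside $\Delta$ is $u_+L$, with $L$ coherent over $\mathcal O_{\mathfrak Z,\mathbb Q}$.

**Lemma 7.2.** *If $G$ and $\mathbb D_\Delta G$ are lisse, then $G$ is coherent over $\mathcal D^\dagger_P$.*

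*Proof.* We first embed $G$ in an overholonomic module. The map $a=\rho u$ is finite étale over $S\smallsetminus D$. The coherent $F$-$\mathcal D^\dagger_S(D)$-complex $N=\rho_+G$ restricts to $a_*L$ outside $D$. By (S1) and (F2), $N$ is an overconvergent $F$-isocrystal in degree zero. By (F3), the complex
$$G'=R\Gamma^\dagger_Z\rho^!N$$
is overholonomic.

We have $G'\simeq G'({}^\dagger\Delta)$, so $G'$ is also coherent over $\mathcal D^\dagger_P(\Delta)$. Outside $\Delta$ it equals $u_+a^*a_*L$. By (S1), it is concentrated in degree zero.

Again by (S1), $G$ is supported in $Z$. So the adjunction map $G\to\rho^!\rho_+G$ factors through a map $G\to G'$. Let $G_0$ be the kernel of the latter. By adjunction, $\rho_+G_0\to\rho_+G$ is zero.

Outside $\Delta$, (S4) gives $G_0=u_+L_0$ with $L_0\subset L$. The zero map above restricts to the inclusion $a_*L_0\to a_*L$. Thus $L_0=0$, and $G_0=0$ by (S1). So $G\to G'$ is injective.

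In the same way, we get an injection $\mathbb D_\Delta G\to G''$, where $G''$ is overholonomic and coherent over $\mathcal D^\dagger_P(\Delta)$. Dualize it to obtain $\mathbb D_\Delta G''\to G$. The source is $(\mathbb DG'')({}^\dagger\Delta)$, so it is overholonomic. Outside $\Delta$ all these modules are holonomic, and duality is exact on holonomic modules. By (S1), $\mathbb D_\Delta G''$ is a module and the map to $G$ is surjective.

Thus $G$ is the image of a morphism $\mathbb D_\Delta G''\to G'$ of coherent $\mathcal D^\dagger_P$-modules. It is therefore coherent. ∎

*Proof of (D).* Let $E$ be a coherent $F$-$\mathcal D_X^\dagger(T)$-module that is holonomic outside $T$. Let $Z\subset X_0$ be its support as a sheaf, with the reduced structure. By (S1), no component of $Z$ lies in $T$.

We use induction on $n=\dim Z$, for all $X$ and $T$ at once. If $n\le0$, then $E$ vanishes near $T$ and there is nothing to prove. Let $n\ge1$. The assertion is local, so we may assume that $X$ is affine and connected, and that $T$ is defined by a function $g$.

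**Step 1: a finite projection of the support.** Apply Lemma 7.1 to $Z$ and $g$. Lift the $y_i$ to $X$, taking the lift of $y_1$ divisible by a lift of $g$. This gives a map $y:X\to S=\widehat{\mathbb A}^n$.

Choose topological generators $x_1,\dots,x_r$ of $\mathcal O(X)$. They give a closed immersion
$$\iota=(x,y):X\longrightarrow\widehat{\mathbb A}^r\times S.$$
Put $P=\widehat{\mathbb P}^r\times S$, with projection $\rho:P\to S$. Since $Z$ is finite over $S_0$, its image is closed in $P_0$.

Choose a divisor $D\subset S_0$ containing $\{y_1=0\}$ such that $Z$ is finite étale over $S_0\smallsetminus D$. Put $\Delta=\rho^{-1}D$ and $T'=y^{-1}D$. Since $X_0$ is irreducible and maps onto $S_0$, the set $T'$ is a divisor. By the choice of $y_1$, it contains $T$. The smooth affine scheme $Z\smallsetminus T'$ lifts to a smooth closed formal subscheme $\mathfrak Z$ of $X\smallsetminus T'$.

**Step 2: the localization of $E$ is holonomic.** Put $E_1=E({}^\dagger T')$. Let $G$ be the extension by zero of $\iota_+E_1$ to $P$. Since $\iota(Z)$ is closed in $P_0$, this is a coherent $F$-$\mathcal D^\dagger_P(\Delta)$-module.

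Outside $\Delta$, both $G$ and $\mathbb D_\Delta G$ are holonomic $F$-modules supported on $\mathfrak Z$. By (S4) and (D2), they come from holonomic $F$-modules on $\mathfrak Z$. By (F1), these are $\mathcal O_{\mathfrak Z,\mathbb Q}$-coherent outside a closed set of dimension less than $n$. Enlarge $D$ to contain the image of that set. Then $G$ and $\mathbb D_\Delta G$ are lisse.

By Lemma 7.2, $G$ is coherent over $\mathcal D_P^\dagger$. The inverse functor in (S4) is the same with or without a divisor, so $E_1$ is coherent over $\mathcal D^\dagger_X$. By Theorem 2(3), $E_1$ is holonomic.

**Step 3: induction.** The module $E_1$ is also coherent over $\mathcal D_X^\dagger(T)$. Indeed, the kernel of the surjection
$$\mathcal D_X^\dagger(T)\otimes_{\mathcal D_X^\dagger}E_1\to E_1$$
vanishes outside $T$. Each local section of this kernel generates a coherent submodule of the source, which is zero by (S1). So the surjection is an isomorphism.

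The kernel and cokernel of $E\to E_1$ are therefore coherent $F$-$\mathcal D^\dagger_X(T)$-modules. They are holonomic outside $T$, by (D1). They are supported in $Z\cap T'$, which is finite over $D$ and so has dimension less than $n$. By induction, they are holonomic $\mathcal D^\dagger_X$-modules. Hence $E$ is holonomic. ∎

*End of the proof of Theorem 3.* Applying (D) to cohomology sheaves shows that every localization $({}^\dagger T)$ preserves holonomic $F$-complexes. So do smooth pullback and duality [B02, §5.3], [V00]. Hence every holonomic $F$-complex is overholonomic, and the converse is in (F3).

Conjectures (B) and (C) now follow from (F3), and (A) is contained in Theorem 1. Finally, external products preserve holonomic $F$-complexes [B02, 5.3.5(v)]. Up to a shift, the tensor product is the extraordinary inverse image of the external product under the diagonal. It is therefore holonomic by (B). ∎
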